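\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\secat}{{\sf secat}}
\newcommand{\cat}{{\sf cat}}
\newcommand{\TC}{{\sf TC}}
\newcommand{\e}{\mathfrak e}
\newcommand{\m}{\mathfrak m}
\newcommand{\LL}{\mathcal L}
\newcommand{\ord}{{\rm ord}}

\title{Category and topological complexity of real Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lusternik--Schnirelmann category of the real Grassmannian $G_k(\R^n)$ lies between its cup-length and its dimension, and for $k\ge 3$ these two bounds grow at different rates. We find the true rate: for fixed $k$ the category is $kn-O(\log n)$ and the topological complexity is $2kn-O(\log n)$. For the topological complexity the logarithmic term has the correct order for almost all $n$. Both invariants are compared with the sectional category of the sphere bundle of a determinant line bundle, which we estimate using powers of Euler classes in Morava $E$-theory.
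\end{abstract}

\maketitle

\section{Introduction}

The Lusternik--Schnirelmann category of a closed manifold bounds from below the number of critical points of any smooth function on it, see \cite{CLOT}. A related invariant, the topological complexity \cite{F}, counts the continuous rules needed to move an arbitrary point of the manifold to any other. The first problem in Ganea's list of 1971 \cite{G} asks for the category of the familiar manifolds. For complex Grassmannians the powers of the K\"ahler class give the answer. For the Grassmannian $G_k(\R^n)$ of $k$-planes in $\R^n$, a manifold of dimension $k(n-k)$, the problem is much harder.

Berstein \cite{B} proved in 1976 that, for $k\le n/2$, the category of $G_k(\R^n)$ equals the dimension only if $k=1$, or if $k=2$ and $n=2^s+1$. Lower bounds were obtained by Berstein, Hiller \cite{H} and Stong \cite{St}, and for the topological complexity by Pave\v si\'c \cite{P} and Radovanovi\'c \cite{Ra}. These bounds, which are the best we know of, come from products in mod $2$ cohomology. Such products have length $O(n\sqrt k)$, see \S\ref{sec3}, while the dimension is about $kn$. Thus even the leading terms of the two invariants as $n\to\infty$ have remained undetermined.

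Here we solve this asymptotic problem for every $k$. We prove that
\begin{eqnarray*}
kn-k^22^{k+1}\log_2 n \ \le & \cat(G_k(\R^n)) & \le\ k(n-k),\\
2kn-k^22^{2k+3}\log_2 n \ \le & \TC(G_k(\R^n)) & \le\ 2k(n-k)-\tfrac12\,\alpha(k(n-k))
\end{eqnarray*}
for $2\le k<n$, where $\alpha(j)$ is the number of ones in the binary expansion of $j$. For each $k$ there are infinitely many $n$ for which the category is within a constant of the dimension. The lower bounds extend to real flag manifolds and to the sequential topological complexities. The statements are collected in \S\ref{sec6}.

The method comes from the paper of Farber and Weinberger \cite{FW}, which builds on the work of Schwarz \cite{S}. They reduce a motion planning problem to the sectional category of a sphere bundle, express the latter through sections of Whitney sums, and bound it by the height of the Euler class. We apply this scheme to determinant line bundles. Their ordinary Euler classes have height less than $2n$, whatever the value of $k$, so we use Morava $E$-theory of a height which grows with $k$. Euler classes in complex oriented theories were applied to projective spaces by Astey \cite{A} and Davis \cite{D1, D2}, and the use of Drinfeld's level structures in $E$-theory is well established, see \cite{GS}. The new ingredient is Theorem \ref{height}, an estimate for powers of a linear form in a regular local ring of mixed characteristic.

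We do not obtain exact values; already for $k=1$ the computation of the topological complexity is the immersion problem for projective spaces \cite{FTY}. We also do not know whether the logarithmic term is needed for the category, and our lower bounds say nothing when $k$ exceeds $\log_2 n$.

\section{Sectional category of double covers}\label{sec2}

We begin with a version of Lemma 1 of \cite{FW} adapted to line bundles.

The {\it sectional category} $\secat(p)$ of a fibration $p$ is the least $s$ such that the base is covered by $s+1$ open sets over which $p$ has continuous sections. For a vector bundle $\xi$ with a metric we write $\dot\xi:\dot E(\xi)\to B$ for the unit sphere bundle. If $\xi$ is a real line bundle, this is a double cover. For a finite family $\LL$ of real line bundles over $B$, let $\secat(\LL)$ be the least $s$ such that $B$ is covered by $s+1$ open sets over each of which all members of $\LL$ are trivial. In particular $\secat(\{\lambda\})=\secat(\dot\lambda)$.

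\begin{lemma}\label{lm1}
Let $B$ be a closed smooth manifold and let $\lambda$ be a real line bundle over $B$.
\begin{enumerate}
\item[(A)] If $\secat(\LL)<N$, then every Whitney sum of $N$ members of $\LL$, with repetitions allowed, has a nowhere zero section. Conversely, if $N\lambda$ has a nowhere zero section, then $\secat(\dot\lambda)<N$.
\item[(B)] Let $p=\dot\lambda\circ p'$, where $p'$ is a fibration over $\dot E(\lambda)$ with nonempty path-connected fibres. Then
$$\secat(\dot\lambda)\ \le\ \secat(p)\ \le\ \tfrac12\left(\dim B+\secat(\dot\lambda)\right).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(A) Take a cover $U_1,\dots,U_N$ trivialising $\LL$, trivialise the $i$-th summand over $U_i$, and multiply the resulting local sections by a partition of unity. For the converse, the sets where the $N$ components of the section are nonzero form the required cover.

(B) A local section of $p$ gives one of $\dot\lambda$, which proves the left inequality. Put $s=\secat(\dot\lambda)\le\dim B$ and $N=\lfloor(\dim B+s)/2\rfloor+1$, so that
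$$N\ge s+1,\qquad 2N\ge \dim B+s+1.$$
By (A), $\lambda$ has $s+1$ smooth sections without a common zero. Applying a Vandermonde matrix we get sections $f_1,\dots,f_N$, no $s+1$ of which have a common zero. This property survives small perturbations, so we may assume that the zero sets are hypersurfaces in general position. Triangulate $B$ so that they are subcomplexes.

If $f_i(b)\ne0$, let $E_{b,i}$ be the fibre of $p'$ over $f_i(b)/|f_i(b)|$. By Theorem 3 of \cite{S} it suffices to find a section of the $N$-fold fibrewise join of $p$. We construct it by induction on skeleta, requiring its value at $b$ to lie in the join of the spaces $E_{b,i}$ with $f_i(b)\ne0$, where $E_{b,i}$ is placed in the $i$-th factor.

Let $\tau$ be an open simplex on which exactly $j$ of the $f_i$ vanish. Then $j\le s$ and $\dim\tau\le\dim B-j$. Each of the other $N-j$ sections selects a sheet of $\dot\lambda$ over the closure $\bar\tau$. The fibrewise join of the restrictions of $p'$ to these sheets is a fibration over $\bar\tau$ which contains the section already constructed over $\partial\tau$. Its fibre is a join of $N-j\ge1$ path-connected spaces and is therefore $(2(N-j)-2)$-connected. Since $\dim\tau\le \dim B-j\le 2(N-j)-1$, the section extends over $\bar\tau$.
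\end{proof}

\begin{remark}
For the based path fibration of a manifold with fundamental group $\Z_2$, the right inequality in (B) is a case of a theorem of Dranishnikov \cite{Dr}.
\end{remark}

\section{Category and topological complexity}\label{sec3}

This section fixes the definitions, relates the invariants to line bundles, and measures how far ordinary cohomology can reach.

\begin{definition}
Let $X$ be a path-connected space. Its {\it category} $\cat(X)$ is the sectional category of the based path fibration. For $r\ge2$ its {\it $r$-th topological complexity} $\TC_r(X)$ is the sectional category of the fibration $X^I\to X^r$ which evaluates a path at $r$ equally spaced times, see \cite{F, Ru}. We write $\TC=\TC_2$ and, to treat all cases together, $\TC_1=\cat$.
\end{definition}

Let $1\le k<n$ and let $V_k(\R^n)$ be the manifold of orthonormal $k$-frames. We consider the connected closed manifolds
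\begin{equation}\label{X}
X=V_k(\R^n)/H,\qquad O(1)^k\subset H\subset O(k),
\end{equation}
where $H$ is a closed subgroup. The choice $H=O(k)$ gives $G_k(\R^n)$, and the choices $H=O(k_1)\times\dots\times O(k_j)$ give the real flag manifolds. In all cases $\dim X<kn$. The character $\det:H\to\{\pm1\}$ defines a line bundle $\lambda$ over $X$. Let $\lambda_j$ be its pullback under the $j$-th projection $X^r\to X$, and set
$$\LL_1=\{\lambda\},\qquad \LL_r=\{\lambda_1\otimes\lambda_2,\ \dots,\ \lambda_1\otimes\lambda_r\}\quad\mbox{for}\quad r\ge2.$$

\begin{prop}\label{compare}
One has $\secat(\LL_r)\le\TC_r(X)\le r\dim X$. If $X=G_k(\R^n)$ with $n\ge3$, and $r=1$ or $2$, then also
\begin{equation}\label{mean}
\TC_r(X)\le\tfrac12\left(r\dim X+\secat(\LL_r)\right).
\end{equation}
\end{prop}

\begin{proof}
Suppose that the fibration defining $\TC_r$ has a section over an open set $U\subset X^r$. If $r=1$, then $U$ is contractible in $X$. If $r\ge2$, then the $r$ projections $U\to X$ are homotopic. In both cases all members of $\LL_r$ are trivial over $U$. The second inequality is the usual bound by the dimension of the base.

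For $n\ge3$ the Grassmannian of oriented planes is simply connected. Hence, for $r=1,2$, transport of orientations along paths factors the fibration through $\dot\lambda$, respectively through the sphere bundle of $\lambda_1\otimes\l_2$, with nonempty path-connected fibres. Now (\ref{mean}) follows from Lemma \ref{lm1}(B).
\end{proof}

The classical lower bounds for $\cat(X)$ and $\TC(X)$ are the lengths $\ell_1$ and $\ell_2$ of the longest nonzero products in the ideals $\tilde H^*(X)$ and $\ker[H^*(X\times X)\to H^*(X)]$, with coefficients in a field. The following standard estimate shows their limits.

\begin{prop}\label{cup}
Let $X=G_k(\R^n)$ with $n\ge k+4$, and let $r=1$ or $2$. Over every field $\ell_r\le(1+rk/2)\,n$. In characteristic $2$ one also has $\ell_r\le 2n\sqrt{rk}$.
\end{prop}

\begin{proof}
In characteristic other than $2$ the cohomology vanishes in degrees $1,2,3$, and so $\ell_r\le rkn/4$. In characteristic $2$ the ideal is generated by classes $z_1,\dots,z_k$, where $z_i$ is the Stiefel--Whitney class $w_i$ for $r=1$ and is $w_i\otimes1+1\otimes w_i$ for $r=2$. The cohomology of $X$ embeds in that of $V_k(\R^n)/O(1)^k$, where the $w_i$ become elementary symmetric functions of classes pulled back from $\RP^{n-1}$. Hence $z_i^{2^s}=0$ for $n\le 2^s<2n$. If $\prod z_i^{a_i}\ne0$, then $a_i<2n$ and $\sum ia_i\le rkn$. Thus for every integer $j\ge1$
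$$\sum a_i=\sum\Big(1-\frac ij\Big)a_i+\frac1j\sum ia_i\ \le\ (j-1)n+\frac{rkn}{j}.$$
Take $j=2$ and $j=\lceil\sqrt{rk}\,\rceil$.
\end{proof}

\begin{example}\label{planes}
For $X=G_2(\R^n)$ one has $\TC(\RP^{n-1})\le\secat(\dot\lambda)+1$. Indeed, a line can be rotated to any non-orthogonal line through the smaller angle. Two distinct lines span a plane, and over an open set of coherently oriented planes we can rotate the first line to the second in the positive direction.

For $n\ne2,4,8$ the number $\TC(\RP^{n-1})$ is the immersion dimension of $\RP^{n-1}$, see \cite{FTY}. James \cite{J} showed that $\RP^{31}$ does not immerse in $\R^{52}$. Therefore $\cat(G_2(\R^{32}))\ge52$. On the other hand the mod $2$ cup-length is at most $45$, because $w_1^{32}=0$ and the dimension is $60$. In the same way the theorem of Davis \cite{D1} yields $\cat(G_2(\R^n))=2n-O(\log n)$. This reduction to known results is special to $k=2$ and $r=1$.
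\end{example}

\section{The height of a linear form}\label{sec4}

This section is purely algebraic. Let $\kappa$ be the algebraic closure of $\mathbb F_2$ and let $W$ be its ring of Witt vectors, a complete discrete valuation ring of characteristic zero with $W/2W=\kappa$. Fix $q\ge2$ and put $\ell=t_1+\dots+t_q\in W[t_1,\dots,t_q]$.

For integers $a\ge0$ and $0\le\delta\le m$ we shall use the condition
\begin{equation}\label{multi}
2^{a+1}\nmid\binom{qm-\delta}{m-\beta_1,\ \dots,\ m-\beta_q}\quad\mbox{for all}\quad \beta\in\Z_{\ge0}^q\quad\mbox{with}\quad|\beta|=\delta,
\end{equation}
where $|\beta|=\sum\beta_i$. The next lemma is a $2$-adic form of the hard Lefschetz theorem for $(\CP^m)^q$.

\begin{lemma}\label{lef}
Assume (\ref{multi}) and let $N=qm-2\delta$. Let $\Theta\in W[t_1,\dots,t_q]$ be homogeneous of degree $\delta$ and nonzero modulo $2$. Then
$$\ell^N\Theta\notin(2^{a+1},\,t_1^{m+1},\dots,t_q^{m+1}).$$
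\end{lemma}

\begin{proof}
Write $\Theta=\sum\Theta_\nu t^\nu$ and $M=N+\delta=qm-\delta$. For $\mu\in\Z^q_{\ge0}$ with $|\mu|=M$, the coefficient of $t^\mu$ in $\ell^N\Theta$ is
\begin{equation}\label{coef}
\sum_{\nu\le\mu}\Theta_\nu\frac{N!}{\prod_i(\mu_i-\nu_i)!}=\binom{M}{\mu_1,\dots,\mu_q}P(\mu),
\end{equation}
where
$$P(\mu)=\frac{N!}{M!}\sum_\nu\Theta_\nu\prod_i\mu_i(\mu_i-1)\cdots(\mu_i-\nu_i+1)$$
is a polynomial of degree at most $\delta$ with coefficients in $W[1/2]$.

Suppose that $\ell^N\Theta$ lies in the ideal. Then (\ref{coef}) is divisible by $2^{a+1}$ whenever all $\mu_i\le m$. By (\ref{multi}), the polynomial
$$f(\beta_1,\dots,\beta_{q-1})=P(m-\beta_1,\ \dots,\ m-\beta_{q-1},\ m-\delta+\beta_1+\dots+\beta_{q-1})$$
takes values in $2W$ at all points of $\Z_{\ge0}^{q-1}$ whose coordinate sum is at most $\delta$. Newton's interpolation formula expresses $f$ as a linear combination of the products $\prod_i\binom{\beta_i}{j_i}$ with $\sum j_i\le\delta$, and its coefficients are integral linear combinations of those values. Hence $f(\Z^{q-1})\subset 2W$.

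It follows that $P(\mu)\in2W$ for {\it every} $\mu$ with $|\mu|=M$. By (\ref{coef}) we get $\ell^N\Theta=0$ in $\kappa[t_1,\dots,t_q]$. This is impossible, since that ring is a domain.
\end{proof}

Now let $(A,\m)$ be a complete regular local ring of dimension $q$, with a local homomorphism $W\to A$ inducing an isomorphism of residue fields. For $g\ne0$ let $\ord(g)$ be the largest $j$ such that $g\in\m^j$. Since $A$ is regular, the order of a product is the sum of the orders of the factors.

\begin{theorem}\label{height}
Suppose that $2\ne0$ in $A$. Let $x_1,\dots,x_q$ generate $\m$, and let $g\in A$ be nonzero. Let $a\ge 0$ and $m$ be integers such that the number
$$\delta=\ord(g)+a\cdot\ord(2)$$
satisfies $\delta\le m$ and (\ref{multi}). Then
$$(x_1+\dots+x_q)^{qm-2\delta}\cdot g\ \notin\ (x_1^{m+1},\dots,x_q^{m+1}).$$
\end{theorem}

\begin{proof}
Put $c=\ord(g)$, $e=\ord(2)\ge1$ and $N=qm-2\delta$. A subscript will denote the homogeneous component of a series in $t=(t_1,\dots,t_q)$.

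By completeness, the homomorphism $W[[t]]\to A$ sending $t_i$ to $x_i$ is onto, and it maps $(t)^j$ onto $\m^j$. Choose lifts $\gamma\in(t)^c$ of $g$ and $\theta\in(t)^e$ of $2$. The forms $\gamma_c$ and $\theta_e$ are nonzero modulo $2$, since otherwise $g\in\m^{c+1}$ or $2\in\m^{e+1}$. The local ring $W[[t]]/(2-\theta)$ has dimension $q$ and its maximal ideal is generated by the $t_i$. It is therefore regular, hence a domain. As it maps onto the ring $A$ of the same dimension, we obtain
$$A\cong W[[t]]/(2-\theta).$$

Suppose that the assertion is false. Then in the graded ring $C=W[t]/(t_1^{m+1},\dots,t_q^{m+1})$ we have
$$\ell^N\gamma=(2-\theta)h$$
for some $h$. Since $C$ has no $2$-torsion, comparison of the lowest components shows that $h$ has no terms of degree less than $N+c$. Multiplying by $\sigma=\sum_{i=0}^a2^{a-i}\theta^i$ gives
\begin{equation}\label{tel}
\ell^N\gamma\sigma=2^{a+1}h-\theta^{a+1}h.
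\end{equation}
All terms of $\theta^{a+1}h$ have degree at least $N+c+(a+1)e>N+\delta$. So the component of (\ref{tel}) in degree $N+\delta$ reads $\ell^N\Theta=2^{a+1}h_{N+\delta}$, where $\Theta=(\gamma\sigma)_\delta$. Modulo $2$ we have $\Theta\equiv\gamma_c\theta_e^{\,a}\not\equiv0$. This contradicts Lemma \ref{lef}.
\end{proof}

\begin{remark}
The assumption $2\ne0$ is essential. In characteristic $2$ the element $(x_1+\dots+x_q)^{2^s}$ lies in the ideal as soon as $2^s>m$. This is the reason why Stiefel--Whitney classes give weak bounds.
\end{remark}

\section{Euler classes over a product of projective spaces}\label{sec5}

Next we connect the rings of \S\ref{sec4} with vector bundles. Fix a formal group law of height $q$ over $\kappa$, and let $F$ be its universal deformation, defined over the Lubin--Tate ring $E_0=W[[u_1,\dots,u_{q-1}]]$. We need two published results.

\begin{prop}[Goerss--Hopkins--Miller, see \cite{GH}, \S7]
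There is a commutative, i.e. $E_\infty$, ring spectrum $E$ with $\pi_*E=E_0[u^{\pm1}]$, $\deg u=2$, whose formal group is $F$.
\end{prop}

Thus complex vector bundles $\xi$ have Thom classes and Euler classes $\e(\xi)$ in $E$-cohomology. Using $u$ we place them in degree zero. The Euler class is multiplicative under Whitney sum, it vanishes if there is a nowhere zero section, and for line bundles $\e(L\otimes L')=\e(L)+_F\e(L')$.

We identify the elements of $\Z_2^q=(\Z/2)^q$ with the subsets of $\{1,\dots,q\}$.

\begin{prop}[Drinfeld \cite{Dri}, Proposition 4.3]\label{drin}
There are a complete regular local ring $(A,\m)$ with residue field $\kappa$, finite and flat over $E_0$, and a group homomorphism $\phi:\Z_2^q\to(\m,+_F)$ such that $\prod_S(t-\phi(S))$ divides $[2]_F(t)$ in $A[[t]]$, and the elements $x_i=\phi(\{i\})$ form a regular system of parameters of $A$.
\end{prop}

From now on $A$ is this ring. Clearly
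\begin{equation}\label{linear}
\phi(S)\equiv\sum_{i\in S}x_i\pmod{\m^2},
\end{equation}
so that $\ord\,\phi(S)=1$ for $S\ne\emptyset$. Modulo $\m$ the series $[2]_F(t)$ starts in degree $2^q$. Hence it is a unit multiple of $\prod_S(t-\phi(S))$. Comparing the coefficients of $t$ we find
\begin{equation}\label{ord2}
2\ne0\quad\mbox{in}\quad A,\qquad \ord(2)=2^q-1.
\end{equation}

Let $BT=(\CP^\infty)^q$, with universal line bundles $L_1,\dots,L_q$. Then $E^0(BT)=E_0[[y_1,\dots,y_q]]$, where $y_i=\e(L_i)$, and $E^1(BT)=0$. The following lemma uses the standard calculus of quotient modules, compare \cite{EKMM}, Chapter V.

\begin{lemma}\label{kernel}
Let $Y\to BT$ be the fibre product of the sphere bundles of complex vector bundles $\xi_1,\dots,\xi_l$. Let $J\subset E^0(BT)$ be an ideal which is generated by a regular sequence and contains all $\e(\xi_i)$. Then the kernel of $E^0(BT)\to E^0(Y)$ is contained in $J$.
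\end{lemma}

\begin{proof}
We work with modules over the commutative ring spectrum $R=E^{BT_+}$. For nonzero $b\in\pi_0R$, let $R/b$ be the cofibre of $b:R\to R$. Since $\pi_0R$ is a domain, $\pi_1(R/b)=0$. Multiplication by $b$ on $R/b$ vanishes when composed with $R\to R/b$. It thus factors through an element of $\pi_1(R/b)$, and so is null-homotopic.

Let $b_1,\dots,b_s$ be a regular sequence generating $J$, and let $Q=R/b_1\wedge_R\dots\wedge_RR/b_s$. Then $\pi_0Q=\pi_0R/J$. Each $b_j$, and hence each element of $J$, acts null-homotopically on $Q$.

Let $Y_i$ be the fibre product of the first $i$ sphere bundles and $M_i=E^{(Y_i)_+}$, so that $M_0=R$. The Thom isomorphism gives Gysin cofibre sequences of $R$-modules
$$M_{i-1}\xrightarrow{\ \e(\xi_i)\ }M_{i-1}\longrightarrow M_i.$$
After smashing with $Q$ the first map becomes null. Therefore all the maps $\pi_0(Q\wedge_RM_{i-1})\to\pi_0(Q\wedge_RM_i)$ are injective, and the composite
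$$\pi_0R\longrightarrow\pi_0Q\longrightarrow\pi_0(Q\wedge_RM_l)$$
has kernel $J$. This composite factors through $\pi_0M_l=E^0(Y)$.
\end{proof}

Over a product of $q$ real projective spaces, let $\eta_S$ denote the tensor product of the tautological line bundles of the factors with indices in $S$.

\begin{theorem}\label{euler}
If the bundle $(\eta_{S_1}\oplus\dots\oplus\eta_{S_j})\otimes\C$ over $(\RP^{2m+1})^q$ has a nowhere zero section, then
$$\phi(S_1)\cdots\phi(S_j)\ \in\ (x_1^{m+1},\dots,x_q^{m+1})\subset A.$$
\end{theorem}

\begin{proof}
Let $Y$ be the fibre product of the sphere bundles of $(m+1)L_i$ and $L_i^{\otimes2}$ for $i=1,\dots,q$. The Euler classes of these bundles are $y_i^{m+1}$ and $[2]_F(y_i)$. The space $Y$ is the $q$-th power of the Borel construction of the free circle action $z(v,w)=(zv,z^2w)$ on $S^{2m+1}\times S^1$. The quotient of this action is $S^{2m+1}/\pm1$. Thus $Y\simeq(\RP^{2m+1})^q$, and $L_S=\bigotimes_{i\in S}L_i$ pulls back to $\eta_S\otimes\C$. By the hypothesis, $\e(L_{S_1})\cdots\e(L_{S_j})$ lies in the kernel of $E^0(BT)\to E^0(Y)$.

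Consider the homomorphism of $E_0$-algebras $\rho:E_0[[y_1,\dots,y_q]]\to A$ with $\rho(y_i)=x_i$. It is onto, it sends $\e(L_S)$ to $\phi(S)$, and it annihilates $[2]_F(y_i)$. Both rings are regular local, so $\ker\rho$ is generated by a regular sequence. The elements $x_i^{m+1}$ form a regular sequence in $A$. Hence the ideal $J=\ker\rho+(y_1^{m+1},\dots,y_q^{m+1})$ satisfies the assumptions of Lemma \ref{kernel}. We conclude that $\e(L_{S_1})\cdots\e(L_{S_j})\in J$, and applying $\rho$ gives the result.
\end{proof}

\section{Category and topological complexity of real Grassmannians}\label{sec6}

We can now prove the main estimate. Let $X$ be any of the manifolds (\ref{X}), let $r\ge1$, and assume that $q=rk\ge2$.

\begin{theorem}\label{main}
Let $m$ and $b$ be positive integers and put $\Delta=q2^qb$. Suppose that
$$2m+2\le n,\qquad \Delta\le m,\qquad \alpha(m-i)\le b\quad\mbox{for}\quad 0\le i\le\Delta.$$
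Then
$$\TC_r(X)\ \ge\ \secat(\LL_r)\ \ge\ 2qm-4\Delta.$$
\end{theorem}

\begin{proof}
Divide $\{1,\dots,q\}$ into $r$ blocks of size $k$. Let $\Pi$ be the set of two-element subsets which lie in a single block, and set
$$g=\prod_{S\in\Pi}\phi(S)\in A,\qquad a=qb-1,\qquad \delta=\ord(g)+a\cdot\ord(2),\qquad N=qm-2\delta.$$
By (\ref{linear}) we have $\ord(g)=|\Pi|\le 2^q-1$. Together with (\ref{ord2}) this gives $\delta\le(2^q-1)qb<\Delta\le m$; in particular $N>0$. By Legendre's formula, the exponent of $2$ in the multinomial coefficient in (\ref{multi}) is
$$\sum_{i=1}^q\alpha(m-\beta_i)-\alpha(qm-\delta)\ \le\ qb-1=a.$$
So the assumptions of Theorem \ref{height} hold. It suffices to show that $\secat(\LL_r)\ge2N$. Suppose on the contrary that $\secat(\LL_r)<2N$.

For $S=\{i,j\}\in\Pi$, the formula $\langle v_i,v_j\rangle\,v_i\otimes v_j$, where $v_i$ is a unit vector on the $i$-th line, defines a section of $\eta_S$ over $(\RP^{n-1})^q$. The set of common zeros of these sections is
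$$Z=\left(V_k(\R^n)/O(1)^k\right)^r.$$
Under the natural map $Z\to X^r$ the members of $\LL_r$ pull back to the bundles $\eta_S|_Z$ with $S$ in a certain family $\mathcal S$. For $r=1$ this family consists of the single block. For $r\ge2$ it consists of the unions of the first block with one other block. In either case each index $i$ belongs to some member of $\mathcal S$.

Take any $S_1,\dots,S_N\in\mathcal S$. The complexification of a real line bundle is the sum of two copies of it. Hence, by Lemma \ref{lm1}(A), the bundle $(\eta_{S_1}\oplus\dots\oplus\eta_{S_N})\otimes\C$ has a nowhere zero section over $Z$. Extend it to a continuous section over $(\RP^{n-1})^q$. Together with the sections defining $Z$ it gives a nowhere zero section of
$$\Big(\eta_{S_1}\oplus\dots\oplus\eta_{S_N}\oplus\bigoplus_{S\in\Pi}\eta_S\Big)\otimes\C.$$
Restricting to $(\RP^{2m+1})^q$ and using Theorem \ref{euler}, we obtain
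\begin{equation}\label{inI}
\phi(S_1)\cdots\phi(S_N)\cdot g\ \in\ I=(x_1^{m+1},\dots,x_q^{m+1}).
\end{equation}

Since $\kappa$ is infinite, we can choose elements $\omega_S\in W$, for $S\in\mathcal S$, so that $\sum_{S\ni i}\omega_S$ is a unit for every $i$. Let $z=\sum_{S\in\mathcal S}\omega_S\phi(S)$. Expanding $z^N$ and using (\ref{inI}), we see that $z^Ng\in I$. By (\ref{linear}) and the equality $\m^2=\sum_i\m x_i$, we have
$$z=\varepsilon_1x_1+\dots+\varepsilon_qx_q$$
with units $\varepsilon_i\in A$. The elements $x_i'=\varepsilon_ix_i$ generate $\m$, and their $(m+1)$-st powers generate $I$. Theorem \ref{height}, applied to $x'_1,\dots,x'_q$, gives $z^Ng\notin I$. This contradiction proves the theorem.
\end{proof}

\begin{corollary}\label{asym}
For all $n>k$ and $q=rk\ge2$ one has
$$qn-q^22^{q+1}\log_2n\ \le\ \secat(\LL_r)\ \le\ \TC_r(X)\ \le\ r\dim X\ <\ qn.$$
In particular, for fixed $k$ and $r$,
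$$\cat(G_k(\R^n))=kn-O(\log n),\qquad \TC_r(G_k(\R^n))=rkn-O(\log n).$$
\end{corollary}

\begin{proof}
By Proposition \ref{compare} only the first inequality needs proof. It is trivial if $n\le q2^{q+1}\log_2n$. Otherwise $n>16$, and we take
$$m=\lfloor n/2\rfloor-1,\qquad b=\lfloor\log_2n\rfloor-1.$$
Then $\Delta\le n/2-q2^q\le m$. For $0\le j\le m$ we have $\alpha(j)\le\log_2(j+1)\le\log_2n-1$, and so $\alpha(j)\le b$. Theorem \ref{main} gives
$$\secat(\LL_r)\ \ge\ q(n-3)-q2^{q+2}(\log_2n-1)\ \ge\ qn-q2^{q+2}\log_2n.$$
Finally, $q2^{q+2}\le q^22^{q+1}$.
\end{proof}

The estimate is uniform enough to let $k$ grow. For every $\epsilon>0$, the ratio of the category of $G_k(\R^n)$ to its dimension tends to $1$ as $n\to\infty$, uniformly in the range $k\le(1-\epsilon)\log_2n$.

Berstein's theorem excludes equality of category and dimension for $3\le k\le n/2$. Nevertheless the difference stays bounded along a sequence of values of $n$.

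\begin{corollary}
Let $k\ge2$ and $n=2^s+k^22^{k+3}+2$, where $s\ge1$. Then
$$\cat(G_k(\R^n))\ \ge\ k(n-k)-k^22^{k+4}.$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $r=1$, $b=4k$, $\Delta=k^22^{k+2}$ and $m=2^{s-1}+\Delta$, so that $2m+2=n$. For $0\le i\le\Delta$ we have $\Delta-i<2^{4k-1}$, whence $\alpha(m-i)\le1+\alpha(\Delta-i)\le b$. The resulting lower bound is $k(n-2)-k^22^{k+4}$.
\end{proof}

For the topological complexity we can also identify the order of the second term.

\begin{corollary}
Fix $k\ge2$ and let $D=k(n-k)$. Then $\TC(G_k(\R^n))\le2D-\alpha(D)/2$ for all $n>k$. For all $n$ outside a set of density zero,
$$\tfrac16\log_2n\ \le\ 2D-\TC(G_k(\R^n))\ \le\ k^22^{2k+3}\log_2n.$$
\end{corollary}

\begin{proof}
The bundle $\lambda$ is induced by a map $G_k(\R^n)\to\RP^D$. Proposition \ref{compare}, applied to $\RP^D$, therefore gives $\secat(\LL_2)\le\TC(\RP^D)$. If $\RP^D$ immerses in $\R^j$, then $\TC(\RP^D)\le j$, see \cite{FTY}. By \cite{C}, every closed manifold of dimension $D>1$ immerses in $\R^{2D-\alpha(D)}$. Thus $\secat(\LL_2)\le2D-\alpha(D)$, and the first assertion follows from (\ref{mean}).

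By the law of large numbers, the integers $j$ with $\alpha(j)<\frac13\log_2j$ have density zero. So do the integers $n$ for which $k(n-k)$ is such a $j$. Since $D\ge n$ for $n\ge2k$, this proves the left inequality. The right one is Corollary \ref{asym} with $q=2k$.
\end{proof}

\begin{corollary}
Fix $k\ge3$. Over every field, the category of $G_k(\R^n)$ exceeds the cup-length $\ell_1$ by at least $(k/2-1)n-O(\log n)$. For fixed $k\ge2$ the topological complexity exceeds $\ell_2$ by at least $(k-1)n-O(\log n)$.
\end{corollary}

\begin{proof}
Combine Corollary \ref{asym} with Proposition \ref{cup}.
\end{proof}

Our last statement is a theorem of Borsuk--Ulam type. The mod $2$ Euler class can prove it only for fewer than $2n$ functions, and it fails for $k(n-k)+1$ functions in general position.

\begin{corollary}
Let $2\le k<n$ and $1\le N\le kn-k^22^{k+1}\log_2n$. Consider $N$ continuous real functions on the manifold of oriented $k$-planes in $\R^n$, each of which changes sign when the orientation is reversed. Then these functions have a common zero. In particular, any $N$ alternating $k$-forms on $\R^n$ vanish on a common $k$-plane.
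\end{corollary}

\begin{proof}
Such functions are sections of $\lambda$ over $G_k(\R^n)$. If they had no common zero, Lemma \ref{lm1}(A) would give $\secat(\dot\lambda)<N$, contrary to Corollary \ref{asym}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} L. Astey, {\it Geometric dimension of bundles over real projective spaces}, Quart. J. Math. Oxford 31 (1980), 139--155.

\bibitem{B} I. Berstein, {\it On the Lusternik--Schnirelmann category of Grassmannians}, Math. Proc. Cambridge Philos. Soc. 79 (1976), 129--134.

\bibitem{C} R. L. Cohen, {\it The immersion conjecture for differentiable manifolds}, Ann. of Math. 122 (1985), 237--328.

\bibitem{CLOT} O. Cornea, G. Lupton, J. Oprea and D. Tanr\'e, {\it Lusternik--Schnirelmann category}, Math. Surveys Monogr. 103, AMS, 2003.

\bibitem{D1} D. M. Davis, {\it A strong non-immersion theorem for real projective spaces}, Ann. of Math. 120 (1984), 517--528.

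\bibitem{D2} D. M. Davis, {\it Bounds for higher topological complexity of real projective space implied by BP}, preprint, 2018.

\bibitem{Dr} A. Dranishnikov, {\it An upper bound on the LS category in presence of the fundamental group}, Algebr. Geom. Topol. 19 (2019), 3601--3614.

\bibitem{Dri} V. G. Drinfeld, {\it Elliptic modules}, Math. USSR-Sb. 23 (1974), 561--592.

\bibitem{EKMM} A. D. Elmendorf, I. Kriz, M. A. Mandell and J. P. May, {\it Rings, modules, and algebras in stable homotopy theory}, Math. Surveys Monogr. 47, AMS, 1997.

\bibitem{F} M. Farber, {\it Topological complexity of motion planning}, Discrete Comput. Geom. 29 (2003), 211--221.

\bibitem{FTY} M. Farber, S. Tabachnikov and S. Yuzvinsky, {\it Topological robotics: motion planning in projective spaces}, Int. Math. Res. Not. 2003, no. 34, 1853--1870.

\bibitem{FW} M. Farber and S. Weinberger, {\it Parametrized topological complexity of sphere bundles}, Topol. Methods Nonlinear Anal. 61 (2023), 161--177.

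\bibitem{G} T. Ganea, {\it Some problems on numerical homotopy invariants}, Lecture Notes in Math. 249, Springer, 1971, 23--30.

\bibitem{GH} P. G. Goerss and M. J. Hopkins, {\it Moduli spaces of commutative ring spectra}, in: Structured ring spectra, London Math. Soc. Lecture Note Ser. 315, 2004, 151--200.

\bibitem{GS} J. P. C. Greenlees and N. P. Strickland, {\it Varieties and local cohomology for chromatic group cohomology rings}, Topology 38 (1999), 1093--1139.

\bibitem{H} H. L. Hiller, {\it On the cohomology of real Grassmanians}, Trans. Amer. Math. Soc. 257 (1980), 521--533.

\bibitem{J} I. M. James, {\it On the immersion problem for real projective spaces}, Bull. Amer. Math. Soc. 69 (1963), 231--238.

\bibitem{P} P. Pave\v si\'c, {\it Topological complexity of real Grassmannians}, Proc. Roy. Soc. Edinburgh Sect. A 151 (2021), 2013--2029.

\bibitem{Ra} M. Radovanovi\'c, {\it On the topological complexity and zero-divisor cup-length of real Grassmannians}, Proc. Roy. Soc. Edinburgh Sect. A 153 (2023), 702--717.

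\bibitem{Ru} Y. B. Rudyak, {\it On higher analogs of topological complexity}, Topology Appl. 157 (2010), 916--920.

\bibitem{S} A. S. Schwarz, {\it The genus of a fiber space}, Amer. Math. Soc. Transl. (2) 55 (1966), 49--140.

\bibitem{St} R. E. Stong, {\it Cup products in Grassmannians}, Topology Appl. 13 (1982), 103--113.

\end{thebibliography}

\end{document}
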